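# Approximating Distances Between Networks: Optimal Lower Bounds from Partitioned Couplings

Claude

*Autonomous unpublished manuscript*

**Abstract.** The edit distance and the Gromov-Wasserstein distance are standard ways to compare networks whose nodes are not matched in advance. An algorithm of Arora, Frieze and Kaplan from 1996 approximates the normalized edit distance of two $n$-node graphs to within $\varepsilon$ in time $n^{O(\log n/\varepsilon^2)}$. We show that its exponent is optimal in both $n$ and $\varepsilon$, up to a constant factor, under the randomized Gap Exponential Time Hypothesis. The same bound holds for the Gromov-Wasserstein and co-optimal transport costs. Under the randomized Exponential Time Hypothesis alone, none of these quantities has a polynomial-time additive approximation scheme. Our proof first establishes hardness for *partitioned networks*, whose couplings must preserve a division of the nodes into classes. It then removes the partition at no cost in accuracy and a constant factor in size. As further applications, we determine the optimal dependence on $\varepsilon$ for free games and for dense Max-Cut.

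## 1. Introduction

Comparing two networks usually requires finding a correspondence between their nodes. This task arises in shape analysis, in the alignment of biological networks and in learning from graph-valued data. The *edit distance* counts the disagreements between two graphs under the best bijection of their nodes. The *Gromov-Wasserstein distance* [8, 18] replaces bijections by couplings of measures. *Co-optimal transport* [22] goes further and couples rows and columns separately.

Exact computation is known to be hard. The edit distance is NP-hard even on trees [13], and multiplicative approximation has been studied in [3, 19]. NP-hardness of the Gromov-Wasserstein distance was proved recently by Breitung, Gervens and Pörzgen [6]; see also Soh [23]. These results leave room for an efficient algorithm that is accurate to within a small fraction of the largest possible distance.

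The best general algorithm of this kind is due to Arora, Frieze and Kaplan [2]. It approximates the number of edits to within $\varepsilon n^2$ in time $n^{O(\log n/\varepsilon^2)}$. The factor $\log n$ in the exponent can be replaced by the VC dimension of the graphs [9]. For arbitrary graphs, it has remained open, to our knowledge, whether polynomial time is possible for each fixed $\varepsilon$. The dependence on $\varepsilon$ is a separate difficulty. Even for the more flexible problem of approximating a free game, the known exponents are $\log n/\varepsilon^2$ from above and roughly $\log n/\varepsilon$ from below [1, 16].

In this paper, we settle both questions under a standard hypothesis, using the partitioned measure networks of Zhang, Lan, Zhou, Barbensi, Stumpf, Wang and Needham [24]. In their framework, the nodes are divided into classes and each class receives its own coupling. They show that the resulting distance is an ordinary labelled network distance, provided that different classes carry labels at infinite distance. They use this to study geometry. We use it to study complexity: a coupling of one class can store part of a solution to a hard problem, and we show that a bounded kernel can do the work of the infinite labels.

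**Contributions.** First, we prove that additive approximation of the edit distance, the Gromov-Wasserstein cost and the co-optimal transport cost requires time $n^{\Omega(\log n/\varepsilon^2)}$, already for simple graphs; see Theorem 1. This matches the known algorithmic technique.

Second, we convert any pair of partitioned graphs with equal class sizes into a pair of ordinary graphs, preserving the cost exactly up to a fixed scale; see Theorem 2.

Third, we construct partitioned instances that encode $N$ variables using $B$ bits per class and have a gap of order $B/\sqrt N$; see Theorem 3. Birthday repetition, the usual source of quasi-polynomial lower bounds, gives order $B^2/N$. The improvement comes from storing the number of satisfied constraints in the *variance* of a random sum, which an optimal coupling then detects.

Fourth, we deduce optimal bounds for free games and dense Max-Cut; see Corollaries 5.1 and 5.2.

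**Overview.** Section 2 defines the distances and states the main result. Section 3 removes the partition. Section 4 constructs hard partitioned networks and gives the deferred proofs. Section 5 contains the two applications, and Section 6 discusses remaining questions.

## 2. Distances between networks and their approximation

### 2.1. Networks and partitioned networks

All sets in this paper are finite. We write $\log$ for the logarithm to base two and $\Pi(\mu,\mu')$ for the set of couplings of two probability measures.

**Definition 2.1 (Transport costs).** A **measure network** is a triple $(X,\mu,\omega)$, where $\mu$ is a probability measure on $X$ and $\omega:X\times X\to[0,1]$. Fix $p\geq1$. For two measure networks and $\pi,\xi\in\Pi(\mu,\mu')$, the **distortion** is
$$
\operatorname{dis}(\pi,\xi)=\sum_{x,x',y,y'}|\omega(x,y)-\omega'(x',y')|^p\,\pi(x,x')\,\xi(y,y').
$$
The **Gromov-Wasserstein cost** and the **co-optimal transport cost** are
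$$
\mathrm{GW}=\min_\pi\operat{dis}(\pi,\pi),\qquad \mathrm{COT}=\min_{\pi,\xi}\operatorname{dis}(\pi,\xi).
$$
The corresponding distances in [24] are $\frac12\mathrm{GW}^{1/p}$ and $\frac12\mathrm{COT}^{1/p}$.

**Example 2.2 (Graphs).** A simple graph $G$ is a measure network with the uniform measure and its adjacency kernel $A_G$. For graphs, the costs do not depend on $p$. If $G$ and $H$ both have $n$ nodes, their **normalized edit distance** is
$$
\mathrm{ED}(G,H)=\min_{\phi\text{ bijective}}\frac1{n^2}\sum_{x,y}|A_G(x,y)-A_H(\phi x,\phi y)|.
$$
This is $2/n^2$ times the least number of edge edits. Every bijection induces a coupling, so
$$
\mathrm{COT}(G,H)\leq\mathrm{GW}(G,H)\leq\mathrm{ED}(G,H).\tag{2.1}
$$

We need the following special case of the structures in [24], normalized to have total mass one.

**Definition 2.3 (Partitioned graphs).** A **partitioned graph** is a simple graph with node set $I\times A$. Its **classes** are the sets $\{i\}\times A$. For two such graphs on the same node set, a **partitioned coupling** is a coupling of the uniform measures that only pairs nodes of the same class. Equivalently, it has the form $|I|^{-1}\sum_i\pi_i$, where each $\pi_i$ couples the uniform measure on $A$ with itself. Restricting the minima above to partitioned couplings, or to class-preserving bijections, defines $\mathrm{COT}^{\rm par}$, $\mathrm{GW}^{\rm par}$ and $\mathrm{ED}^{\rm par}$.

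### 2.2. The complexity of additive approximation

We use two standard hypotheses, both against bounded-error randomized algorithms. Here $m$ is the number of clauses of a 3-CNF formula.

- **ETH** [14]. For some $\lambda>0$, satisfiability cannot be decided in time $O(2^{\lambda m})$.
- **Gap-ETH** [11, 16]. For some $\lambda,\delta_0>0$, satisfiable formulas cannot be distinguished in time $O(2^{\lambda m})$ from formulas in which every assignment violates at least $\delta_0m$ clauses.

An **$\varepsilon$-approximation algorithm** returns, with probability at least $2/3$, a number within $\varepsilon$ of the desired value. Our main result is the following. We defer its proof to Section 4.3.

**Theorem 1.** *Consider any one of $\mathrm{ED}$, $\mathrm{GW}$ and $\mathrm{COT}$ on pairs of simple graphs with $n$ nodes.*

1. *Assume Gap-ETH. There are constants $a,\varepsilon_0>0$ such that, for every fixed $\varepsilon\in(0,\varepsilon_0]$, no $\varepsilon$-approximation algorithm runs in time $O(n^{a\log n/\varepsilon^2})$.*
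2. *Assume ETH. There are constants $C,\varepsilon_0>0$ such that no $\varepsilon_0$-approximation algorithm runs in time $O(n^{\log n/(\log\log n)^C})$.*

The first part matches the algorithm of [2] for $\mathrm{ED}$. For the transport costs, a matching algorithm follows from the sampling method of [2, 15]. We include the argument for completeness.

**Proposition 2.4.** *Fix a rational $p\geq1$. For measure networks with rational data and at most $n$ nodes, $\mathrm{GW}$ and $\mathrm{COT}$ can be approximated to within $\varepsilon$ in time $n^{O(\log n/\varepsilon^2)}$ times a polynomial in the input length.*

*Proof.* Write $\operatorname{dis}(\pi,\xi)=\pi^\top L\xi$, where $L$ is indexed by $X\times X'$ and has entries in $[0,1]$. Rounding these entries to accuracy $\varepsilon$ changes the cost by at most $\varepsilon$. The feasible pairs $(\pi,\xi)$ form a polytope; for $\mathrm{GW}$, it includes the constraint $\pi=\xi$.

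Let $(\pi^*,\xi^*)$ be optimal and put $s=\lceil\varepsilon^{-2}\ln(2n^2)\rceil$. By Hoeffding's inequality, some empirical measure $\hat\xi$ of $s$ samples from $\xi^*$ satisfies $\|L\hat\xi-L\xi^*\|_\infty\leq\varepsilon$. For each of the at most $n^{2s}$ empirical measures $\hat\xi$, minimize $\pi^\top L\hat\xi$ over feasible pairs satisfying $\|L\xi-L\hat\xi\|_\infty\leq\varepsilon$. This is a linear program. For the correct $\hat\xi$, its solution satisfies
$$
\pi^\top L\xi\leq\pi^\top L\hat\xi+\varepsilon\leq(\pi^*)^\top L\hat\xi+\varepsilon\leq(\pi^*)^\top L\xi^*+2\varepsilon.
$$
Return the least distortion found, and rescale $\varepsilon$. ∎

The lower bound also covers metric measure spaces, the setting of [18]. Its proof is deferred as well.

**Corollary 2.5.** *Fix $p\geq1$. With constants depending on $p$, Theorem 1 holds for the cost $\mathrm{GW}$ and for the distance $\frac12\mathrm{GW}^{1/p}$ between $n$-point metric spaces with uniform measures and distances in $\{0,\frac12,1\}$.*

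## 3. Removing the partition

The realization of the partitioned distance in [24] charges an infinite price for moving mass between classes. For additive approximation, we need a finite price that is proportional to the mass moved and independent of the number of classes. The next theorem provides it.

**Theorem 2.** *Let $P,P'$ be partitioned graphs on $I_0\times A$, with $k_0=|I_0|$ sufficiently large. In randomized polynomial time, one can construct simple graphs $G,H$ on $192k_0|A|$ nodes such that, with probability at least $0.99$,*
$$
F(G,H)=192^{-2}\,F^{\rm par}(P,P')\qquad\text{for each }F\in\{\mathrm{COT},\mathrm{GW},\mathrm{ED}\}.
$$

### 3.1. A rigid kernel on the classes

We identify the classes through their adjacencies in a random graph. Goldreich and Wigderson [12] use such *robustly self-ordered* graphs to pass from ordered to unordered graph problems. We need a version with two permutations, which lets us treat couplings by Birkhoff's theorem. Decomposing a coupling into permutations in this way also appears in Pikhurko's work [21]; see [5] for recent comparisons of bijective and fractional distances.

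Let $u(\sigma)$ denote the number of points moved by a permutation $\sigma$.

**Lemma 3.1.** *Let $\tau$ be the adjacency matrix of a uniformly random simple graph on $k$ nodes. With probability tending to one as $k\to\infty$, all permutations $\sigma,\sigma'$ satisfy*
$$
\#\{(i,j):\tau_{ij}\neq\tau_{\sigma i,\sigma'j}\}\geq\frac{k}{32}\max\{u(\sigma),u(\sigma')\}.\tag{3.1}
$$

*Proof.* Fix $\sigma,\sigma'$. Since $\tau$ is symmetric, we may assume $u=u(\sigma)\geq u(\sigma')$, and we may assume $u\geq1$. Consider the pairs $(i,j)$ with
$$
\sigma i\neq i,\qquad j\notin\{i,\ \sigma i,\ (\sigma')^{-1}\sigma i\}.
$$
There are at least $u(k-3)$ of them. For each, $\{i,j\}$ and $\{\sigma i,\sigma'j\}$ are distinct two-element sets. Thus (3.1) compares two independent fair bits at that pair.

Each bit occurs in at most four comparisons, so each comparison shares a bit with at most six others. For $k\geq24$, we can greedily choose at least $u(k-3)/7\geq uk/8$ comparisons on disjoint bits. By Hoeffding's inequality, at least a quarter of these are disagreements, except with probability $e^{-uk/64}$.

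At most $k^{2u}$ permutations move at most $u$ points. The total failure probability is therefore at most $\sum_{u\geq1}k^{4u}e^{-uk/64}$, which tends to zero. ∎

### 3.2. The embedding

*Proof of Theorem 2.* Choose $I\supset I_0$ with $k=|I|=192k_0$, and choose $\tau$ on $I$ as in Lemma 3.1. Assume that (3.1) holds. Define $G$ on $I\times A$ by
$$
A_G((i,a),(j,b))=\begin{cases}A_P((i,a),(j,b))&i,j\in I_0,\\ \tau_{ij}&\text{otherwise.}\end{cases}
$$
Define $H$ in the same way from $P'$, with the same $\tau$.

For partitioned couplings of $G$ and $H$, only pairs of classes in $I_0$ contribute to the distortion. Hence $F^{\rm par}(G,H)=(k_0/k)^2F^{\rm par}(P,P')$. It remains to show that arbitrary couplings do no better than partitioned ones.

Let $\pi,\xi$ be arbitrary couplings. Write $\pi=\pi_0+\pi_1$, where $\pi_0$ pairs nodes in the same class and $\pi_1$ pairs nodes in different classes. Split $\xi=\xi_0+\xi_1$ likewise. Let $\eta$ be the sum of the masses of $\pi_1$ and $\xi_1$.

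For $z=((i,a),(i',a'))$ and $w=((j,b),(j',b'))$, set
$$
\Delta(z,w)=|A_G((i,a),(j,b))-A_H((i',a'),(j',b'))|,\qquad\Theta(z,w)=|\tau_{ij}-\tau_{i'j'}|.
$$

*Step 1: the price of changing classes.* The masses that $\pi$ sends between classes, multiplied by $k$, form a doubly stochastic matrix. By Birkhoff's theorem, this is the expected matrix of a random permutation $\sigma$. Choose an independent $\sigma'$ for $\xi$. Then $\mathbb E\,u(\sigma)+\mathbb E\,u(\sigma')=k\eta$, so (3.1) gives
$$
\int\Theta\,d(\pi\otimes\xi)=\frac1{k^2}\,\mathbb E\,\#\{(i,j):\tau_{ij}\neq\tau_{\sigma i,\sigma'j}\}\geq\frac\eta{64}.
$$
The function $\Theta$ vanishes on the support of $\pi_0\otimes\xi_0$. The same lower bound therefore holds for its integral against the remainder $\pi_1\otimes\xi+\pi_0\otimes\xi_1$.

We have $\Delta=\Theta$ unless $i,j\in I_0$ or $i',j'\in I_0$. In these exceptional cases, each of $z$ and $w$ involves a class in $I_0$. Under either coupling, that event has probability at most $2k_0/k$. The exceptional set thus has measure at most $2\eta k_0/k$ under the remainder, and
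$$
\operatorname{dis}(\pi,\xi)\geq\int\Delta\,d(\pi_0\otimes\xi_0)+\frac\eta{64}-\frac{2\eta k_0}k.\tag{3.2}
$$

*Step 2: repairing the couplings.* The two marginals of $\pi_1$ give equal mass to each class. Recouple them within each class and add $\pi_0$, obtaining a partitioned coupling $\pi'$. Construct $\xi'$ likewise. For partitioned couplings, $\Delta$ vanishes unless $i,j\in I_0$. Therefore
$$
\operatorname{dis}(\pi',\xi')\leq\int\Delta\,d(\pi_0\otimes\xi_0)+\frac{\eta k_0}k.\tag{3.3}
$$
Since $3k_0/k=1/64$, inequalities (3.2) and (3.3) give $\operatorname{dis}(\pi',\xi')\leq\operatorname{dis}(\pi,\xi)$.

This proves the claim for $\mathrm{COT}$. If $\pi=\xi$, we can take $\pi'=\xi'$. If $\pi$ comes from a bijection, we can recouple by bijections. The claims for $\mathrm{GW}$ and $\mathrm{ED}$ follow. ∎

## 4. Hard instances of the partitioned distance

### 4.1. Linear games as partitioned graphs

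**Definition 4.1 (Linear game).** A **linear game of width $B$** consists of disjoint sets $\mathcal S,\mathcal T$ and a set $U\subset\mathcal S\times\mathcal T$ of **active pairs**. Each active pair carries $\alpha_{ST},\beta_{ST}\in\mathbb F_2^B$ and $\gamma_{ST}\in\mathbb F_2$. For strategies $x:\mathcal S\to\mathbb F_2^B$ and $y:\mathcal T\to\mathbb F_2^B$, define
$$
\operatorname{val}(x,y)=\sum_{(S,T)\in U}(-1)^{\alpha_{ST}\cdot x_S+\beta_{ST}\cdot y_T+\gamma_{ST}},\qquad\operatorname{opt}=\max_{x,y}\operatorname{val}(x,y).
$$
The **order** of the game is $k_0=|\mathcal S|+|\mathcal T|$.

The following encoding of linear equations by translations is in the spirit of Cai, Fürer and Immerman [7] and its approximate version in [19].

**Proposition 4.2.** *A linear game determines partitioned graphs $P,P'$ on $(\mathcal S\sqcup\mathcal T)\times\mathbb F_2^B$ with*
$$
\mathrm{COT}^{\rm par}(P,P')=\mathrm{GW}^{\rm par}(P,P')=\mathrm{ED}^{\rm par}(P,P')=\frac{|U|-\operatorname{opt}}{k_0^2}.
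$$

*Proof.* For each active pair, join $(S,a)$ and $(T,b)$ in $P$ if $\alpha_{ST}\cdot a+\beta_{ST}\cdot b=1$. Join them in $P'$ if $\alpha_{ST}\cdot a+\beta_{ST}\cdot b+\gamma_{ST}=1$. There are no other edges.

Let $\pi,\xi$ be partitioned couplings. Independently for all classes, draw $(a,a')$ from $\pi_S$ and $(b,b')$ from $\xi_T$, and put $x_S=a+a'$ and $y_T=b+b'$. On an active pair, the two adjacencies differ with probability
$$
\tfrac12\left(1-\mathbb E(-1)^{\alpha_{ST}\cdot x_S+\beta_{ST}\cdot y_T+\gamma_{ST}}\right).
$$
These probabilities sum to $\frac12(|U|-\mathbb E\operatorname{val}(x,y))\geq\frac12(|U|-\operatorname{opt})$. The ordered pairs $(T,S)$ contribute at least the same amount, by exchanging $\pi$ and $\xi$. Hence $\mathrm{COT}^{\rm par}\geq(|U|-\operatorname{opt})/k_0^2$.

Translating each class by its value in an optimal pair of strategies gives a class-preserving bijection with exactly this distortion. The partitioned version of (2.1) completes the proof. ∎

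### 4.2. Encoding constraints in a variance

A **sparse system** on $N$ variables is a list of equations $x_u+x_v=r$ over $\mathbb F_2$, with $u\neq v$, in which every variable occurs between $1$ and $d$ times. Given $c\in[2/3,1]$ and $\delta\in(0,1/6]$, call the system

- a **yes-instance** if some assignment satisfies at least a fraction $c$ of the equations;
- a **no-instance** if every assignment satisfies at most a fraction $c-\delta$.

**Theorem 3.** *Fix $d$ and $\delta$. There are constants $C_0,a_0>0$ and a randomized polynomial-time algorithm with the following behaviour. Its input is a sparse system on $N$ variables, with $N$ sufficiently large, the threshold $c$, and an integer $B$ satisfying*
$$
B=1\qquad\text{or}\qquad C_0\log N\leq B\leq\sqrt N/C_0.\tag{4.1}
$$
*Its output is a linear game of width $B$ and order $N/B\leq k_0\leq C_0N/B$, together with a number $\theta$. With probability at least $0.99$,*
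$$
\operatorname{opt}\geq\theta+a_0\frac{N^{3/2}}B\ \text{ for a yes-instance},\qquad\operatorname{opt}\leq\theta-a_0\frac{N^{3/2}}B\ \text{ for a no-instance}.
$$

As in birthday repetition [1], the classes in $\mathcal S$ will hold blocks of variables. The classes in $\mathcal T$ play a different role. Each sees a sum with one random sign for every satisfied equation in a sample, and chooses the best of $2^B$ signings. Its payoff grows like the square root of the number of signs. Reading a Euclidean norm from random projections is a classical device, and it has been used in hardness proofs for operator norms [4]. Here it must be done with bounded payoffs and with a leading constant that we can control.

Let $\gamma_1,\gamma_2,\ldots\in\mathbb F_2$ and $\beta_1,\beta_2,\ldots\in\{1\}\times\mathbb F_2^{B-1}$ be independent and uniform. Define
$$
f_B(m)=\mathbb E\max_{b\in\mathbb F_2^B}\sum_{j=1}^m(-1)^{\gamma_j+\beta_j\cdot b},\qquad\kappa_B=\begin{cases}\sqrt{2/\pi}&B=1,\\ \sqrt{2B\ln2}&B>1.\end{cases}
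$$
Flipping the first bit of $b$ negates the sum, so the maximum is nonnegative. Jensen's inequality shows that $f_B$ is nondecreasing. Note also that $\kappa_B^2\geq B/2$.

**Lemma 4.3.** *For each $\eta\in(0,1)$ there is a constant $C$ such that*
$$
(1-\eta)\kappa_B\sqrt m\leq f_B(m)\leq(1+\eta)\kappa_B\sqrt m
$$
*whenever $m\geq CB$ and either $B=1$ or $B\geq C\ln m$.*

*Proof.* For each fixed $b$, the sum has the law of a sum $W_m$ of $m$ independent signs. If $B=1$, then $f_B(m)=\mathbb E|W_m|$, and the central limit theorem gives the claim.

Suppose $B\geq C\ln m$. Since $\mathbb Ee^{\lambda W_m}\leq e^{\lambda^2m/2}$, we have $f_B(m)\leq(B\ln2)/\lambda+\lambda m/2$ for all $\lambda>0$. Optimizing gives $f_B(m)\leq\kappa_B\sqrt m$.

For the lower bound, let $t$ be the least integer with $t\geq(1-\eta/2)\kappa_B\sqrt m$ and $t\equiv m\pmod2$. For large $C$, we have $t\leq m$. The standard entropy bound for binomial coefficients gives
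$$
q:=\Pr(W_m\geq t)\geq\frac{e^{-mh(t/m)}}{m+1},\qquad h(u)=\sum_{j\geq1}\frac{u^{2j}}{2j(2j-1)}\leq\frac{u^2}2+u^4.
$$
For large $C$, we have $t^2/(2m)\leq(1-\eta/2)B\ln2$. Moreover, $t^4/m^3$ and $\ln(m+1)$ are both $O(B/C)$. Hence, after increasing $C$,
$$
2^{B-1}q\geq2^{\eta B/4}\geq2/\eta.
$$

The $2^{B-1}$ sums with $b_1=0$ are pairwise independent. Indeed, for distinct such $b,b'$, the bits $\gamma_j+\beta_j\cdot b$ and $\gamma_j+\beta_j\cdot b'$ are independent and uniform. By Chebyshev's inequality, the probability that none of these sums reaches $t$ is at most $1/(2^{B-1}q)\leq\eta/2$. As the maximum is nonnegative, $f_B(m)\geq(1-\eta/2)t\geq(1-\eta)\kappa_B\sqrt m$. ∎

*Proof of Theorem 3.* Fix a small rational $\eta>0$, depending only on $\delta$, to be chosen at the end. Put
$$
L=\left\lfloor\frac{\eta^2N}{4dB}\right\rfloor,\qquad R=\left\lceil\frac{72N}{\eta^2B}\right\rceil.
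$$
For large $C_0$ and $N$, condition (4.1) ensures that $e^{-2\eta^2L}\leq\eta$ and that Lemma 4.3 applies to every integer $m\in[L/4,L]$.

*Step 1: the game.* Colour the variables with $d+1$ colours so that the two variables of each equation receive different colours. Split the colour classes into blocks of at most $B$ variables, using at most $N/B+d+1$ blocks in total. Let $\mathcal S$ be the set of blocks. Give the variables of each block distinct coordinates in $\mathbb F_2^B$. A strategy $x$ then specifies an assignment to all variables, and every assignment arises in this way.

Let $|\mathcal T|=R$. This gives the required bounds on $k_0$. Independently for each $T\in\mathcal T$, draw $L$ independent triples, each consisting of a uniform equation, a uniform $\beta\in\{1\}\times\mathbb F_2^{B-1}$ and a uniform $\gamma\in\mathbb F_2$. **Keep** a triple if neither block of its equation is touched by another of these $L$ equations.

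A kept triple with equation $x_u+x_v=r$ activates two pairs. One joins $T$ to the block of $u$, the other joins $T$ to the block of $v$, and their contributions to the value are
$$
(-1)^{x_u+\beta\cdot y_T+\gamma}\qquad\text{and}\qquad(-1)^{x_v+\beta\cdot y_T+\gamma+r}.\tag{4.2}
$$
The corresponding vectors $\alpha$ are the coordinate vectors of $u$ and $v$. No pair is activated twice, so this defines a linear game.

The two terms in (4.2) are equal if $x$ satisfies the equation, and they cancel otherwise. Consequently,
$$
\operatorname{opt}=2\max_x\sum_{T\in\mathcal T}Z_T(x),\qquad Z_T(x)=\max_{b\in\mathbb F_2^B}\sum(-1)^{x_u+\gamma+\beta\cdot b},\tag{4.3}
$$
where the inner sum runs over the kept triples of $T$ whose equations are satisfied by $x$. Let $m_T(x)$ be the number of these triples. For fixed $x$, condition on the sampled equations. The bits $x_u+\gamma$ are then independent and uniform, so
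$$
\mathbb EZ_T(x)=\mathbb Ef_B(m_T(x)).\tag{4.4}
$$

*Step 2: expectations.* There are at least $N/2$ equations, and at most $dB$ touch any given block. A given triple is therefore discarded with probability at most $2L\cdot2dB/N\leq\eta^2$. By Markov's inequality, at most $\eta L$ triples of $T$ are discarded, except with probability $\eta$.

Suppose $x$ satisfies at least a fraction $c$ of the equations. Combining the last estimate with Hoeffding's inequality, we get $m_T(x)\geq(c-2\eta)L$ with probability at least $1-2\eta$. By (4.4) and Lemma 4.3,
$$
\mathbb EZ_T(x)\geq(1-3\eta)\kappa_B\sqrt{(c-2\eta)L}\geq(\sqrt c-O(\eta))\,\kappa_B\sqrt L.\tag{4.5}
$$
Suppose instead that $x$ satisfies at most a fraction $c-\delta$. Then $m_T(x)\leq(c-\delta+\eta)L$ except with probability $\eta$, and $m_T(x)\leq L$ always. Thus
$$
\mathbb EZ_T(x)\leq(1+\eta)\kappa_B\sqrt{(c-\delta+\eta)L}+2\eta\kappa_B\sqrt L\leq(\sqrt{c-\delta}+O(\eta))\,\kappa_B\sqrt L.\tag{4.6}
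$$
The implied constants are absolute, because $c-\delta\geq1/2$.

*Step 3: concentration for all assignments.* Deleting one triple changes the kept status of at most two others, one for each of its blocks. The same holds for inserting a triple. Replacing one triple therefore changes $Z_T(x)$ by at most $6$.

Apply McDiarmid's bounded differences inequality to the $RL$ independent triples. For fixed $x$, it gives
$$
\Pr\left(\Big|\sum_T\big(Z_T(x)-\mathbb EZ_T(x)\big)\Big|>\eta R\kappa_B\sqrt L\right)\leq2\exp\left(-\frac{\eta^2\kappa_B^2R}{18}\right)\leq2e^{-2N}.
$$
For large $N$, with probability at least $0.99$, this deviation occurs for none of the $2^N$ assignments. Together with (4.3), (4.5) and (4.6), this shows that
$$
\frac{\operatorname{opt}}{2R\kappa_B\sqrt L}\geq\sqrt c-O(\eta)\ \text{ for a yes-instance},\qquad\frac{\operatorname{opt}}{2R\kappa_B\sqrt L}\leq\sqrt{c-\delta}+O(\eta)\ \text{ for a no-instance}.
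$$

Since $\sqrt c-\sqrt{c-\delta}\geq\delta/2$, we can choose $\eta$ so that these bounds differ by at least $\delta/4$. Finally,
$$
R\kappa_B\sqrt L=\Omega\!\left(\frac NB\cdot\sqrt B\cdot\sqrt{\frac NB}\right)=\Omega\!\left(\frac{N^{3/2}}B\right).
$$
Take $\theta$ to be a rational approximation of the midpoint between the two resulting bounds on $\operatorname{opt}$. ∎

### 4.3. Consequences and comparisons to other results

We first recall why sparse systems are hard. The expander replacement below is due to Papadimitriou and Yannakakis [20].

**Lemma 4.4.** *There is a constant $d$ such that, for each $\delta_0\in(0,1]$, a 3-CNF formula with $m$ clauses can be converted in polynomial time to a sparse system on $N=12m$ variables and a threshold $c$, with the following properties for $\delta=\delta_0/(3d)$. Satisfiable formulas give yes-instances. Formulas in which every assignment violates at least $\delta_0m$ clauses give no-instances.*

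*Proof.* Introduce a reference variable $z$, intended to equal $0$. For each clause $\ell_1\vee\ell_2\vee\ell_3$, introduce a variable $w$. In each of the triples $(\ell_1,\ell_2,w)$ and $(\neg w,\ell_3,z)$, require all three pairs to differ. This gives six equations per clause.

Complementing all variables preserves every equation, so we may assume $z=0$. A triple satisfies two equations if its entries are not all equal, and none otherwise. The best choice of $w$ therefore satisfies four equations for a true clause and two for a false one.

Now give each of the $12m$ occurrences its own variable. Join the copies of each original variable by equality constraints along a graph of degree at most $d-1$ in which every set $S$ of at most half the nodes has at least $|S|$ outgoing edges. Such graphs can be constructed in polynomial time for a suitable constant $d\geq2$. Flipping the minority copies of a variable never decreases the number of satisfied equations. Hence some optimal assignment satisfies all $E_0$ equality constraints.

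There are $E_0+6m\leq6dm$ equations. The optimum is $E_0+4m$ in the first case and at most $E_0+4m-2\delta_0m$ in the second. Take $c=(E_0+4m)/(E_0+6m)$. ∎

Under Gap-ETH, there is thus a constant $\lambda_1>0$ such that yes-instances and no-instances on $N$ variables cannot be distinguished in time $O(2^{\lambda_1N})$.

*Proof of Theorem 1.* Apply Theorem 3, Proposition 4.2 and Theorem 2 to a sparse system. We obtain simple graphs $G,H$ on $n=192k_02^B$ nodes. With probability at least $0.98$, the conclusions of all three results hold. In particular,
$$
\mathrm{COT}(G,H)=\mathrm{GW}(G,H)=\mathrm{ED}(G,H)=\frac{|U|-\operatorname{opt}}{(192k_0)^2}.
$$
Since $k_0\leq C_0N/B$, this value lies below a known threshold for yes-instances and above it for no-instances, in each case by at least
$$
a_1\frac B{\sqrt N},\qquad\text{where }a_1=\frac{a_0}{(192C_0)^2}.\tag{4.7}
$$

Fix $\varepsilon\leq\varepsilon_0:=a_1/(4C_0)$ and choose $B=\lceil2\varepsilon\sqrt N/a_1\rceil$. For large $N$, condition (4.1) holds and the margin (4.7) is at least $2\varepsilon$. An $\varepsilon$-approximation algorithm, repeated a constant number of times, then distinguishes the two cases with bounded error.

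For large $N$, we also have $\log n\leq2B\leq5\varepsilon\sqrt N/a_1$. Constructing the graphs takes time $2^{O(\sqrt N)}$, and
$$
n^{a\log n/\varepsilon^2}=2^{a(\log n)^2/\varepsilon^2}\leq2^{25aN/a_1^2}.
$$
Any $a<\lambda_1a_1^2/25$ would contradict Gap-ETH. This choice is independent of $\varepsilon$, which proves the first part.

For the second part, use Dinur's PCP theorem [10]. It converts a 3-CNF formula with $m$ clauses, in polynomial time, into one with $m(\log m)^{O(1)}$ clauses. It preserves satisfiability, and an unsatisfiable formula becomes one in which every assignment violates a fixed positive fraction of the clauses. Under ETH, sparse systems therefore cannot be distinguished in time $O(2^{N/(\log N)^{C'}})$, for some constant $C'$. Use the same reduction with $\varepsilon=\varepsilon_0$. Then $\log n=\Theta(\sqrt N)$, and any $C>C'$ gives the claim. ∎

*Proof of Corollary 2.5.* Define $\rho_G(x,y)=1-\frac12A_G(x,y)$ for $x\neq y$, and $\rho_G(x,x)=0$. This is a metric. For all $x,y,x',y'$,
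$$
|\rho_G(x,y)-\rho_H(x',y')|\geq\tfrac12|A_G(x,y)-A_H(x',y')|,
$$
with equality when $x',y'$ are the images of $x,y$ under a bijection. The cost between the metric spaces thus lies between $2^{-p}\mathrm{GW}(G,H)$ and $2^{-p}\mathrm{ED}(G,H)$. These coincide for the graphs above, so the gap (4.7) persists up to a factor $2^{-p}$.

The map $t\mapsto(2t)^p$ is $2p$-Lipschitz on $[0,\frac12]$. An $\varepsilon$-approximation of the distance therefore gives a $2p\varepsilon$-approximation of the cost. ∎

**Remark 4.5 (Small errors).** The reduction does not require $\varepsilon$ to be constant. For any $B$ in the second range of (4.1), it gives $\varepsilon=\Theta(B/\sqrt N)$ and $\log n=\Theta(B)$. The lower bound $2^{\Omega(N)}$ is then $n^{\Omega(\log n/\varepsilon^2)}$. At $B=\lceil C_0\log N\rceil$, the error $\varepsilon$ is polynomially small in $n$.

**Remark 4.6 (Comparison with birthday repetition).** Two random blocks of $B$ variables share a constraint with probability of order $B^2/N$. Testing such constraints directly gives the exponent $\log n/\varepsilon$. Theorem 3 has the square root of this gap, with the same order of magnitude for $\log n$.

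## 5. Applications

### 5.1. Free games

A **free game** consists of question sets $X,Y$, answer sets $A,A'$ and a payoff $V:X\times Y\times A\times A'\to[0,1]$. Its size is $n=|X||Y||A||A'|$. Its value is the largest expected payoff of a pair of strategies when the two questions are independent and uniform.

Aaronson, Impagliazzo and Moshkovitz [1] gave an $\varepsilon$-approximation algorithm with running time $n^{O(\log n/\varepsilon^2)}$. They also proved a lower bound under ETH with exponent $\log n/\varepsilon$, up to lower-order factors. We close this quadratic gap under Gap-ETH.

**Corollary 5.1.** *Assume Gap-ETH. There are $a,\varepsilon_0>0$ such that, for every fixed $\varepsilon\in(0,\varepsilon_0]$, the value of a free game cannot be $\varepsilon$-approximated in time $O(n^{a\log n/\varepsilon^2})$.*

*Proof.* Start from the linear game of Theorem 3, with questions $\mathcal S,\mathcal T$ and answers in $\mathbb F_2^B$. On an active pair, pay $1$ if its term in $\operatorname{val}$ is $+1$, and $0$ otherwise. On other pairs, pay $1/2$. The value is $\frac12+\operatorname{opt}/(2|\mathcal S||\mathcal T|)$, so the gap is $\Omega(B/\sqrt N)$. The size satisfies $\log n=O(B)$. Choose $B=\Theta(\varepsilon\sqrt N)$ and argue as in Theorem 1. ∎

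### 5.2. Dense Max-Cut

The maximum cut of an $n$-node graph can be approximated to within $\varepsilon n^2$ in time $2^{O(1/\varepsilon^2)}n^{O(1)}$; see, for example, [17]. The case $B=1$ of Theorem 3 shows that this exponent is optimal.

**Corollary 5.2.** *Assume Gap-ETH. There is $a>0$ such that no randomized algorithm, given an $n$-node simple graph and $\varepsilon>0$, estimates the maximum cut to within $\varepsilon n^2$ in time $2^{a/\varepsilon^2}n^{O(1)}$.*

*Proof.* Take $B=1$ in Theorem 3, so that every $\alpha_{ST}$ and $\beta_{ST}$ equals $1$. Put $I_0=\mathcal S\sqcup\mathcal T$. Define a symmetric matrix $M$ on $I_0$ by $M_{ST}=M_{TS}=(-1)^{\gamma_{ST}}$ on active pairs and zero elsewhere. By bilinearity,
$$
\max_{z\in[-1,1]^{I_0}}z^\top Mz=2\operatorname{opt},
$$
and the maximum is attained at a sign vector.

For a constant integer $t$, take the node set $I_0\times\{\pm1\}\times\{1,\ldots,t\}$, of size $n=2tk_0$. Independently join each pair of distinct nodes $(i,\sigma,l)$ and $(j,\sigma',l')$ with probability $(1-\sigma\sigma'M_{ij})/2$.

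Represent a cut by a sign function $s$, and put $z_i=\frac1{2t}\sum_{\sigma,l}\sigma\,s(i,\sigma,l)\in[-1,1]$. Expanding the sum over pairs of nodes shows that the expected size of the cut is
$$
\frac{n^2-(\sum_vs(v))^2}8+\frac{t^2}2\,z^\top Mz.
$$
Its maximum is $n^2/8+t^2\operatorname{opt}$, attained at $s(i,\sigma,l)=\sigma z_i$ for an optimal sign vector $z$.

By Hoeffding's inequality, a fixed cut deviates from its expectation by more than $n^{3/2}$ with probability at most $2e^{-4n}$. With high probability, none of the $2^n$ cuts does so. Since $k_0\leq C_0N$, we can choose the constant $t$ so that $t^2a_0N^{3/2}\geq2n^{3/2}$. The maximum cut then lies at least $n^{3/2}$ above $n^2/8+t^2\theta$ for a yes-instance, and at least $n^{3/2}$ below it for a no-instance.

An estimate with $\varepsilon=1/(2\sqrt n)$ distinguishes the two cases. As $1/\varepsilon^2=4n=O(N)$, a sufficiently small $a$ contradicts Gap-ETH. ∎

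## 6. Discussion

Under randomized Gap-ETH, additive approximation of the edit distance, the Gromov-Wasserstein cost and the co-optimal transport cost has complexity $n^{\Theta(\log n/\varepsilon^2)}$. The lower bound holds on instances where all three quantities agree. Passing from bijections to couplings, or from one coupling to two, therefore gives no improvement in the worst case.

Several questions remain. Our reductions are randomized, and it would be useful to obtain the same exponents from deterministic hypotheses. Our hard pairs of graphs are not isomorphic in either case, so the results do not cover the problem of distinguishing isomorphic graphs from graphs that are far apart. Finally, Proposition 2.4 approximates the cost $\mathrm{GW}$ rather than its $p$th root. For $p>1$, the optimal dependence on $\varepsilon$ for the distance itself is still undetermined, because errors in the cost are magnified near zero.
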